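\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{Thm}{Theorem}
\newtheorem{Le}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Mat}{\R^{N\times d}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\oH}{\overline H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Nonlinear systems in isotropic random media]{Large-scale H\"older and gradient $L^q$ estimates for nonlinear systems in isotropic random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study vector-valued minimizers of random integral functionals whose leading part is $p$-homogeneous, stationary, ergodic and isotropic in law. We prove a large-scale H\"older estimate and a Liouville theorem in every dimension $d$, for every $p>1$ and for any number of components. The integrand is semiconcave but need not be convex, and its realizations need not have any symmetry. For uniformly convex integrands we also prove large-scale Calder\'on--Zygmund estimates for all $q\in(p,p+\min\{p,2\}]$. If the medium is built from independent local data, the scale above which these estimates hold has tails of order $\exp(-cR^d)$. As applications we obtain a uniform H\"older estimate in the homogenization of the $p$-Laplace system and, for $p\le2$, a variance bound of central limit order for the minimal energy. The H\"older estimate fails if either isotropy or ergodicity is dropped.
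\end{abstract}

\maketitle

\section{Introduction}

We are concerned with minimizers $u\in W^{1,p}(B;\R^N)$ of
\begin{equation}\label{func}
\int_B F(x,u,\nabla u)\,dx
\end{equation}
among all maps with the same boundary values. Here $B\subset\R^d$ is a large ball, $d\ge2$, $N\ge1$, $1<p<\infty$, and $F$ describes a random medium with heterogeneities of unit size. A model case, written in macroscopic variables, is the $p$-Laplace system
\begin{equation}\label{model}
\diver\big(a(x/\eps)|\nabla u|^{p-2}\nabla u\big)=0 .
\end{equation}
We ask whether the De Giorgi--Nash estimate holds on large scales, that is, whether there are $\alpha>0$ and a finite random radius $r_*$ such that
\begin{equation}\label{goal}
\fint_{B_r}|\nabla u|^p\le C\Big(\frac Rr\Big)^{p(1-\alpha)}\fint_{B_R}|\nabla u|^p\qquad\text{for } r_*\le r\le R .
\end{equation}
Small radii have to be excluded in general, by De Giorgi's example \cite{DG}.

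Large-scale regularity originates in the work of Avellaneda and Lin \cite{AL} on periodic linear systems. For random media it was developed by Armstrong and Smart \cite{AS}, Armstrong and Mourrat \cite{AM}, and Gloria, Neukamm and Otto \cite{GNO}. Gradient $L^q$ estimates are due to Armstrong and Daniel \cite{AD}, and periodic equations of $p$-Laplace type were treated by Koch and Sch\"affner \cite{KS}. In all these works regularity is inherited from the homogenized problem.

For nonlinear systems there may be nothing to inherit, since smooth uniformly convex integrands can have unbounded minimizers \cite{SY}. Uhlenbeck's theorem \cite{Uhl} does not help even for \eqref{model}. As Clozeau and Gloria \cite{CG} point out, the radial structure is not stable under homogenization, and their error estimate for systems is conditional on the regularity of the homogenized solution. Fischer and Neukamm \cite{FN} impose the radial structure on the homogenized operator where they need regularity for systems with $d\ge3$. For nonconvex energies, Neukamm and Sch\"affner \cite{NS} proved Lipschitz estimates in periodic media at small strains. For large data, Gehring's lemma gives \eqref{goal} only if $p$ exceeds a number close to $d$. To our knowledge, \eqref{goal} has remained open even for \eqref{model} when $N\ge2$, $p\ne2$ and $d$ is large.

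We prove \eqref{goal} for all $d$, $N$ and $p$, without convexity or smallness, when the law of the medium is isotropic. The homogenized integrand $\oH$ then satisfies $\oH(\xi O)=\oH(\xi)$ for all orthogonal $O$. If $N=1$, this makes $\oH$ radial, a situation discussed in \cite{CG}. If $N\ge2$, it only says that $\oH$ is a function of $\xi\xi^T$. Formally, this means $D\oH(\xi)=A(\xi)\xi$ with a symmetric $N\times N$ matrix $A$. This is the splitting condition under which Bul\'{\i}\v cek and Frehse \cite{BF} proved everywhere H\"older continuity, see also \cite{BFS}. Their argument uses a quantitative positivity of $A$, which we cannot verify for $\oH$. We argue by a direct comparison instead, using only properties that survive homogenization. To pass from H\"older continuity to gradient integrability we interpolate with a fractional differentiability estimate. This idea is taken from Bul\'{\i}\v cek, Kalousek, Kaplick\'y and M\'acha \cite{BKKM}, who obtained the range $q<p+2/(1-\alpha)$ for deterministic systems with the splitting condition.

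\subsection{Assumptions}
Put $\theta=\min\{p,2\}$ and $\tau=\max\{p,2\}$, and fix $\Lambda\ge1$. A Carath\'eodory function $h:\R^d\times\Mat\to\R$ is called \emph{admissible} if, for all $x,\xi,\eta$ and $t>0$,
\begin{gather}
h(x,t\xi)=t^ph(x,\xi),\qquad |\xi|^p\le h(x,\xi)\le\Lambda|\xi|^p,\label{growth}\\
|h(x,\xi)-h(x,\eta)|\le\Lambda(|\xi|+|\eta|)^{p-1}|\xi-\eta|,\label{lip}\\
h(x,\xi+\eta)+h(x,\xi-\eta)-2h(x,\xi)\le\Lambda(|\xi|+|\eta|)^{p-\theta}|\eta|^\theta.\label{smooth}
\end{gather}
It is called \emph{uniformly convex} if, in addition,
\begin{equation}\label{convex}
h(x,\xi+\eta)+h(x,\xi-\eta)-2h(x,\xi)\ge\Lambda^{-1}(|\xi|+|\eta|)^{p-\tau}|\eta|^\tau .
\end{equation}
Every $p$-homogeneous function $h(\xi)\ge|\xi|^p$ of class $C^2$ away from the origin is admissible for some $\Lambda$, and so is the minimum of finitely many such functions.

The medium is given by a jointly measurable random integrand $H(\omega,x,\xi)$, admissible for every $\omega$. We usually omit $\omega$. The following two conditions are assumed throughout.
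\begin{itemize}
\item[(S)] There is a measurable, measure preserving and ergodic action $(T_y)_{y\in\R^d}$ on the probability space such that $H(T_y\omega,x,\xi)=H(\omega,x+y,\xi)$.
\item[(I)] For every $O\in O(d)$, the integrand $(x,\xi)\mapsto H(Ox,\xi O^T)$ has the same law as $H$.
\end{itemize}
Laws refer to the $\sigma$-algebra generated by the integrals $\int_U H(x,\xi)\,dx$. For the quantitative statements we add a third condition.
\begin{itemize}
\item[(P)] $H$ is a measurable function of independent random variables $(Z_k)_{k\in\Z^d}$ and is admissible for all their values. There is $\ell>0$ such that $H(x,\cdot)$ depends only on those $Z_k$ with $|k-x|<\ell$.
\end{itemize}
For example, let $\Pi=\{x_i\}$ be a Poisson process with independent marks $O_i$, uniformly distributed in $O(d)$, and let $h(\xi)$ be any admissible integrand. Set $H(x,\xi)=h(\xi O_i)$ if $x_i$ is the unique nearest point to $x$ and $|x-x_i|<1$, and $H(x,\xi)=|\xi|^p$ otherwise. This polycrystal satisfies (S), (I) and (P). So does $a(x)|\xi|^p$ with $a(x)=1+\min\{1,\dist(x,\Pi)\}$.

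Finally, $F$ is any Carath\'eodory function such that
\begin{equation}\label{close}
|F(x,v,\xi)-H(x,\xi)|\le\kappa|\xi|^p+g(x)^p
\end{equation}
with a small constant $\kappa$ and a nonnegative $g\in L^p_{loc}$. This covers $F=H-G(x)\cdot\xi$, with $g=C|G|^{1/(p-1)}$. It also covers integrands that approach $H$ only as $|\xi|\to\infty$, such as $a(x)(1+|\xi|^2)^{p/2}$, with constant $g$.

\subsection{Main results}
By a \emph{minimal radius} we mean a stationary random field $r_*:\R^d\to[1,\infty]$ with $r_*(0)<\infty$ almost surely. The constants $\kappa$, $c$, $C$ below are positive and deterministic. They depend only on the law of $H$, on $d,N,p,\Lambda$ and on the exponent $\alpha$ or $q$. The minimal radii do not depend on $F$, $g$ or $u$.

\begin{Thm}\label{T1}
There is $\alpha_0\in(0,1)$, depending only on $d,p,\Lambda$, such that for every $\alpha\in(0,\alpha_0)$ there are $\kappa$, $C$ and a minimal radius $r_*$ with the following property. If $F$ satisfies \eqref{close} and $u$ minimizes \eqref{func} on $B_R(x)$, then for $r_*(x)\le r\le R$
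\begin{equation}\label{holder}
\fint_{B_r(x)}|\nabla u|^p\le C\Big(\frac Rr\Big)^{p(1-\alpha)}\Big[\fint_{B_R(x)}|\nabla u|^p+\sup_{r\le\rho\le R}\Big(\frac\rho R\Big)^{p(1-\alpha)}\fint_{B_\rho(x)}g^p\Big].
\end{equation}
In particular, almost surely, every map that minimizes $\int H(x,\nabla u)$ on all balls of $\R^d$ and satisfies $\fint_{B_R}|u|^p=o(R^{\alpha p})$ as $R\to\infty$ is constant.
\end{Thm}

\begin{Thm}\label{T2}
Let $H$ be uniformly convex and let
\[
p<q<q_0:=p+\frac{\min\{p,2\}}{1-\alpha_0}.
\]
There are $\kappa$, $C$ and a minimal radius $r_*$ with the following property. If $F$ satisfies \eqref{close}, $B$ is a ball and $u$ minimizes \eqref{func} on $2B$, then
\begin{equation}\label{cz}
\fint_B\Big(\fint_{B_{r_*(x)}(x)}\chi_{2B}|\nabla u|^p\Big)^{\frac qp}dx\le C\Big(\fint_{2B}|\nabla u|^p\Big)^{\frac qp}+C\fint_{2B}g^q .
\end{equation}
The inner average is understood as zero where $r_*(x)=\infty$.
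\end{Thm}

\begin{Thm}\label{T3}
Under {\rm(P)}, the minimal radii in Theorems \ref{T1} and \ref{T2} can be chosen so that $\PP[r_*(0)>R]\le C\exp(-cR^d)$ for all $R>0$.
\end{Thm}

\begin{Cor}\label{C1}
Let $H=a(x)|\xi|^p$ satisfy {\rm(P)}, where $a$ has a deterministic modulus of continuity, and let $0<\alpha<\alpha_0$. There is a random variable $\mathcal X$ with finite moments of all orders such that, for all $\eps\in(0,1]$, every weak solution $u\in W^{1,p}(B_1;\R^N)$ of \eqref{model} satisfies
\[
[u]_{C^{0,\alpha}(B_{1/2})}\le\mathcal X\,\|\nabla u\|_{L^p(B_1)} .
\]
\end{Cor}

\begin{Cor}\label{C2}
Let $1<p\le2$, and let $H$ be uniformly convex and satisfy {\rm(P)}. For a deterministic matrix field $G$ with $|G|\le\chi_{B_1}$, put
\[
\mathcal E_\eps=\min\Big\{\int_{\R^d}\big(H(x/\eps,\nabla u)-G\cdot\nabla u\big)\,dx:\ \nabla u\in L^p(\R^d)\Big\}.
\]
Then $\Var\mathcal E_\eps\le C\eps^d$ for all $\eps\in(0,1]$.
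\end{Cor}

\begin{Rem}\label{R1}
For $p=2$ one may take $\alpha_0=3/(4\Lambda)$, whatever $d$ and $N$ are. We do not claim that $\alpha_0$ or $q_0$ is optimal, and we prove no Lipschitz estimate. Theorem \ref{T1} is false without {\rm(I)}, and also without ergodicity, see Lemma \ref{counter}.
\end{Rem}

Section \ref{tools} recalls the qualitative homogenization theory and defines the minimal radius. In Section \ref{comparison} we estimate minimizers of the homogenized functional and transfer the estimates to one large ball of the medium. Section \ref{proofs} contains the proofs of the results above. The appendix contains a stability lemma and the counterexample.

\section{Auxiliary tools and notation}\label{tools}

We write $B_r=B_r(0)$ and $Q_L=(0,L)^d$. Cubes are open and parallel to the axes, and a cube is rational if its vertices are. The centered maximal operator is denoted by $M$. For functions $0\le f_1\le f_2$ on a measure space, H\"older's inequality gives
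\begin{equation}\label{hold}
\|f_1\|_p^\tau\le\|f_2\|_p^{\tau-p}\int f_2^{p-\tau}f_1^\tau ,
\end{equation}
where the integrand is zero on $\{f_2=0\}$.

For an admissible $h$ and a bounded open set $U$, let
\[
m_h(\xi,U)=\inf\Big\{\fint_U h(x,\xi+\nabla\varphi)\,dx:\ \varphi\in W^{1,p}_0(U;\R^N)\Big\}.
\]
Comparison with $\varphi=0$ shows that the infimum may be restricted to those $\varphi$ for which
\begin{equation}\label{apriori}
\fint_U|\xi+\nabla\varphi|^p\le\Lambda|\xi|^p .
\end{equation}
The function $m_h(\cdot,U)$ satisfies \eqref{growth}. By \eqref{lip} and \eqref{apriori}, it is locally Lipschitz, uniformly in $h$ and $U$.

\begin{Le}\label{gamma}
Let $h_j$ be admissible and let $h_\infty:\Mat\to\R$ be continuous. Assume that $m_{h_j}(\xi,U)\to h_\infty(\xi)$ for all rational $\xi$ and all rational cubes $U$. Then $h_\infty$ is quasiconvex, and the following holds on every bounded Lipschitz domain $V$.
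\begin{itemize}
\item[(a)] If $v_j\rightharpoonup v$ in $W^{1,p}(V)$, then $\liminf\int_V h_j(x,\nabla v_j)\ge\int_V h_\infty(\nabla v)$.
\item[(b)] For each $v\in W^{1,p}(V)$ there are $v_j\in v+W_0^{1,p}(V)$ with $v_j\rightharpoonup v$ and $\int_V h_j(x,\nabla v_j)\to\int_V h_\infty(\nabla v)$.
\end{itemize}
\end{Le}

This lemma is known. By \cite[Chapters 11 and 12]{BD}, every subsequence has a further subsequence for which (a) and (b) hold with some quasiconvex integrand $f(x,\xi)$ in place of $h_\infty$. The Dirichlet minima then converge, so $m_f(\xi,U)=h_\infty(\xi)$. For almost every $x$, the value $f(x,\xi)$ is the limit of $m_f(\xi,U)$ as $U$ shrinks to $x$, see \cite{DM2,BFLM}. Hence $f=h_\infty$.

Put $\oH_L(\xi)=\EE\,m_H(\xi,Q_L)$. By the subadditive ergodic theorem \cite{AK}, as applied in \cite{DM1,MM}, the limit $\oH(\xi)=\lim_{L\to\infty}\oH_L(\xi)$ exists, and $m_H(\xi,rU)\to\oH(\xi)$ almost surely as $r\to\infty$, for every $\xi$ and every cube $U$. By the ordinary ergodic theorem, $\fint_{rU}m_H(\xi,y+Q_L)\,dy\to\oH_L(\xi)$ almost surely.

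\begin{Le}\label{hom}
The function $\oH$ is rank-one convex and satisfies $\oH(\xi O)=\oH(\xi)$ for all $O\in O(d)$. It satisfies \eqref{growth}, and it satisfies \eqref{smooth} with the constant $\Lambda^{2-\theta/p}$. If $H$ is uniformly convex, then $\oH$ satisfies \eqref{convex} with a constant depending only on $p$ and $\Lambda$.
\end{Le}

\begin{proof}
Property \eqref{growth} is inherited from $m_H$. Lemma \ref{gamma} applies almost surely to $h_j(x,\xi)=H(jx,\xi)$. Hence $\oH$ is quasiconvex, and therefore rank-one convex, and $m_H(\xi,B_j)\to\oH(\xi)$ almost surely. Let $H^O(x,\xi)=H(Ox,\xi O^T)$. A change of variables gives $m_{H^O}(\xi O,B_j)=m_H(\xi,B_j)$. Taking expectations and using (I), we find $\oH(\xi O)=\oH(\xi)$.

Write $m=m_H(\cdot,Q_L)$. We use one almost optimal $\varphi$ for $\xi$ as a competitor for both $\xi+\eta$ and $\xi-\eta$. By \eqref{smooth}, \eqref{apriori} and Jensen's inequality,
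\[
m(\xi+\eta)+m(\xi-\eta)-2m(\xi)\le\Lambda\big(\Lambda^{1/p}|\xi|+|\eta|\big)^{p-\theta}|\eta|^\theta .
\]
In the uniformly convex case, let $\varphi_\pm$ be optimal for $\xi\pm\eta$ and write $\xi\pm\eta+\nabla\varphi_\pm=\Sigma\pm\Delta$. Then $\Sigma$ is a competitor for $m(\xi)$, and $\Delta$ has mean $\eta$. By \eqref{convex}, \eqref{hold} and \eqref{apriori},
\[
m(\xi+\eta)+m(\xi-\eta)-2m(\xi)\ge\Lambda^{-1}\fint_{Q_L}(|\Sigma|+|\Delta|)^{p-\tau}|\Delta|^\tau\ge c(|\xi|+|\eta|)^{p-\tau}|\eta|^\tau .
\]
It remains to let $L\to\infty$ in both inequalities.
\end{proof}

We now measure how far a given integrand is from being homogenized. Let $(\xi_k,U_k,L_k)_{k\ge1}$ enumerate all triples consisting of a rational matrix of norm at most one, a rational cube and a positive integer. For an admissible $h$, set
\begin{multline}\label{defX}
X_h(x,r)=\sum_{k\ge1}2^{-k}\Big(\big|m_h(\xi_k,x+rU_k)-\oH(\xi_k)\big|\\
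+\Big|\fint_{x+rU_k}m_h(\xi_k,y+Q_{L_k})\,dy-\oH_{L_k}(\xi_k)\Big|\Big).
\end{multline}
Each absolute value is at most $\Lambda$, so $X_H(0,r)\to0$ almost surely as $r\to\infty$. For $\delta\in(0,1)$, define
\begin{equation}\label{defr}
r_\delta(x)=\inf\big\{2^n:\ 2^n\ge1/\delta,\ X_H(x,2^k)\le\delta\text{ for all }k\ge n\big\}.
\end{equation}
This is a minimal radius. In the theorems we shall take $r_*=r_\delta$ with a small $\delta$.

\section{Comparison}\label{comparison}

\subsection{The homogenized problem and its estimates}
In this subsection, $w\in W^{1,p}(B_1;\R^N)$ minimizes $\int\oH(\nabla w)$ with respect to compactly supported variations.

\subsubsection{Decay of the energy}
The next lemma takes the place of the H\"older estimate of \cite{BF}. Radial competitors of a similar kind are used for multiple-valued functions in \cite{DS}. The point here is that reflections cancel the linear term in the cost of the competitor.

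\begin{Le}\label{decay}
There is $\alpha_0=\alpha_0(d,p,\Lambda)\in(0,1)$ such that, whenever $B_r(x)\subset B_R(x)\subset B_1$,
\[
\fint_{B_r(x)}\oH(\nabla w)\le\Big(\frac Rr\Big)^{p(1-\alpha_0)}\fint_{B_R(x)}\oH(\nabla w).
\]
\end{Le}

\begin{proof}
For $p>d$ this is trivial with $\alpha_0=1-d/p$. Let $p\le d$ and $E(r)=\int_{B_r(x)}\oH(\nabla w)$. It suffices to prove that
\begin{equation}\label{ode}
rE'(r)\ge(d-p+p\alpha_0)E(r)\quad\text{for almost every }r\in(0,R).
\end{equation}
For almost every $r$, the trace of $w$ on $\partial B_r(x)$ belongs to $W^{1,p}$, its gradient is the tangential part of $\nabla w$, and $E'(r)=\int_{\partial B_r(x)}\oH(\nabla w)$. Fix such an $r$. After a translation and a dilation, the sphere becomes $S=\partial B_1$. We may also assume that $w$ has mean zero on $S$.

For $\nu\in S$, let $\xi=\nabla w(\nu)(I-\nu\otimes\nu)$ be the tangential gradient. For every $b\in\R^N$,
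\[
(\xi+b\otimes\nu)(I-2\nu\otimes\nu)=\xi-b\otimes\nu .
\]
By Lemma \ref{hom}, the function $b\mapsto\oH(\xi+b\otimes\nu)$ is therefore even. Rank-one convexity and \eqref{smooth} now give
\begin{equation}\label{even}
\oH(\xi)\le\oH(\xi+b\otimes\nu)\le\oH(\xi)+\tfrac12\Lambda^{2-\theta/p}(|\xi|+|b|)^{p-\theta}|b|^\theta .
\end{equation}
With $b=\nabla w\,\nu$, the first inequality yields $\int_S\oH(\xi)\le E'(1)$.

For $\beta\in(0,1)$, define $v(\rho\nu)=\rho^\beta w(\nu)$. Then $\nabla v=\rho^{\beta-1}(\xi+\beta w\otimes\nu)$, so $v\in W^{1,p}(B_1)$, and $v=w$ on $S$. Poincar\'e's inequality on the sphere gives
\[
\int_S|w|^p\le C(d,p)\int_S|\xi|^p\le C(d,p)\int_S\oH(\xi).
\]
By minimality, homogeneity and \eqref{even}, there is $K=K(d,p,\Lambda)$ such that
\[
(d-p+p\beta)E(1)\le\int_S\oH(\xi+\beta w\otimes\nu)\le(1+K\beta^\theta)\int_S\oH(\xi)\le(1+K\beta^\theta)E'(1).
\]
Since $\theta>1$, we can choose $\beta$ so small that $(d-p+p\beta)/(1+K\beta^\theta)>d-p$. This proves \eqref{ode} with some $\alpha_0\in(0,\beta)$.
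\end{proof}

If $p=2$, the Poincar\'e constant is $1/(d-1)$, so we may take $K=\Lambda/(2(d-1))$. Moreover $\Lambda\ge2$, by \eqref{smooth} with $\xi=0$. The choice $\beta=1/\Lambda$ gives
\[
\frac{d-2+2\beta}{1+K\beta^2}\ge d-2+2\beta-(d-1)K\beta^2=d-2+\frac3{2\Lambda},
\]
which is the value of $\alpha_0$ stated in Remark \ref{R1}.

\subsubsection{Fractional differentiability}
In the next two lemmas, $H$ is uniformly convex and $\fint_{B_1}|\nabla w|^p\le1$. Put
\[
W(y,y')=\big(|\nabla w(y)|+|\nabla w(y')|\big)^{p-\tau}|\nabla w(y)-\nabla w(y')|^\tau .
\]
We use difference quotients at the level of the functional, in the spirit of \cite{Sav}.

\begin{Le}\label{frac}
For $|z|\le1/16$ we have $\int_{B_{3/4}}W(y,y+z)\,dy\le C|z|^\theta$.
\end{Le}

\begin{proof}
The map $w'=w(\cdot+z)$ is a minimizer on $B_{7/8}$. Write $\nabla w'=\Sigma+\Delta$ and $\nabla w=\Sigma-\Delta$. At each point, define the even convex function
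\[
\mathcal S(\eta)=\oH(\Sigma+\eta)+\oH(\Sigma-\eta)-2\oH(\Sigma).
\]
Take $\psi\in C_c^\infty(B_{7/8};[0,1])$ with $\psi=1$ on $B_{3/4}$, and put
\[
\varphi=\tfrac12\psi^p(w'-w),\qquad\zeta=\tfrac p2(w'-w)\otimes\nabla\psi .
\]
We compare $w$ with $w+\varphi$ and $w'$ with $w'-\varphi$. Adding the two inequalities gives $\int\mathcal S(\Delta)\le\int\mathcal S(\Delta-\nabla\varphi)$. Where $\psi>0$, we have $\Delta-\nabla\varphi=(1-\psi^p)\Delta-\psi^p\zeta/\psi$. By convexity and \eqref{smooth},
\[
\int\psi^p\mathcal S(\Delta)\le\int_{\{\psi>0\}}\psi^p\mathcal S(\zeta/\psi)\le C\int_{B_{7/8}}(|\Sigma|+|\zeta|)^{p-\theta}|\zeta|^\theta\le C|z|^\theta .
\]
The last step uses H\"older's inequality and $\|\zeta\|_p\le C|z|$. Finally, $\mathcal S(\Delta)\ge cW(y,y+z)$ by \eqref{convex}.
\end{proof}

\subsubsection{Interpolation of the two estimates}
The following lemma is the counterpart of the interpolation in \cite{BKKM}. Working with local averages allows us to treat $p\ge2$ and $p<2$ together.

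\begin{Le}\label{interp}
For every $q\in[p,q_0)$ we have $\|\nabla w\|_{L^q(B_{1/2})}\le C(d,N,p,\Lambda,q)$.
\end{Le}

\begin{proof}
Since $q_0>p+\theta>\tau$, we may assume that $q\ge\tau$. For $x\in B_{1/2}$ and $r\le1/32$, let
\[
e_r(x)=\Big(\fint_{B_r(x)}\fint_{B_r(x)}|\nabla w(y)-\nabla w(y')|^p\,dy\,dy'\Big)^{1/p}.
\]
Lemma \ref{decay} gives $(\fint_{B_r(x)}|\nabla w|^p)^{1/p}\le Cr^{\alpha_0-1}$, and hence $e_r\le Cr^{\alpha_0-1}$. We use this bound for the factor $e_r^{q-\tau}$, and \eqref{hold} for the factor $e_r^\tau$. The result is
\[
e_r(x)^q\le Cr^{(\alpha_0-1)(q-p)}\fint_{B_r(x)}\fint_{B_r(x)}W(y,y')\,dy\,dy'.
\]
By Fubini's theorem and Lemma \ref{frac},
\[
\int_{B_{1/2}}e_r^q\le Cr^{(\alpha_0-1)(q-p)}\fint_{B_{2r}}\int_{B_{3/4}}W(y,y+z)\,dy\,dz\le Cr^{\theta-(1-\alpha_0)(q-p)} .
\]
The last exponent is positive because $q<q_0$. At Lebesgue points, telescoping the averages of $\nabla w$ gives $|\nabla w|\le C+C\sum_{k\ge5}e_{2^{-k}}$. This series converges in $L^q(B_{1/2})$.
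\end{proof}

\subsection{Almost minimizers}
We call $u$ a \emph{$\delta$-minimizer} for $h$ on a ball $B$ if $\fint_B|\nabla u|^p\le1$ and
\[
\fint_Bh(x,\nabla u)\le\fint_Bh(x,\nabla v)+\delta\qquad\text{for all }v\in u+W_0^{1,p}(B;\R^N).
\]

\begin{Le}\label{normal}
Let \eqref{close} hold with $\kappa=\delta/(\Lambda+3)$, and let $u$ minimize \eqref{func} on $B$. If $t>0$, $\fint_B|\nabla u|^p\le t^p$ and $\fint_Bg^p\le\kappa t^p$, then $u/t$ is a $\delta$-minimizer for $H$ on $B$.
\end{Le}

\begin{proof}
Only competitors $v$ with $\fint_BH(x,\nabla v)\le\fint_BH(x,\nabla u)$ matter, and they satisfy $\fint_B|\nabla v|^p\le\Lambda t^p$. Applying \eqref{close} to $u$ and to $v$, we get
\[
\fint_BH(x,\nabla u)\le\fint_BH(x,\nabla v)+(\Lambda+3)\kappa t^p .
\]
Now divide by $t^p$ and use the homogeneity of $H$.
\end{proof}

\begin{Le}\label{compact}
Let $H_j$ be admissible, $r_j\ge j$ and $X_{H_j}(x_j,r_j)\le1/j$. Put $h_j(y,\xi)=H_j(x_j+r_jy,\xi)$, and let $u_j$ be a $1/j$-minimizer for $h_j$ on $B_1$ with mean zero. Then a subsequence converges weakly in $W^{1,p}(B_1)$ to a map $w$ with $\fint_{B_1}|\nabla w|^p\le1$. This map minimizes $\int\oH(\nabla w)$ with respect to compactly supported variations, and along the subsequence
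\begin{equation}\label{energy}
\limsup_{j\to\infty}\int_Vh_j(y,\nabla u_j)\le\int_V\oH(\nabla w)\qquad\text{for every compact }V\subset B_1 .
\end{equation}
\end{Le}

\begin{proof}
By \eqref{defX} and homogeneity, Lemma \ref{gamma} applies to $h_j$ with $h_\infty=\oH$. Along a subsequence, $u_j\rightharpoonup w$ and the measures $h_j(y,\nabla u_j)\,dy$ converge weakly to a finite measure $\mu$ on $B_1$. Part (a), applied on small balls, gives $\mu\ge\oH(\nabla w)\,dy$.

Let $v\in W^{1,p}(B_1)$ coincide with $w$ outside $B_s$, where $s<1$, and let $v_j$ be given by part (b) on $B_1$. Choose $s<t<t'<1$ with $\mu(\partial B_t)=0$, and put $Y=B_{t'}\setminus\overline B_t$. Part (a) holds on each of the sets $B_t$, $Y$ and $B_1\setminus\overline B_{t'}$, while the total energies of $v_j$ converge. Hence the energies of $v_j$ converge on each of these sets.

Let $\psi\in C_c^\infty(B_{t'};[0,1])$ equal $1$ on $B_t$, and compare $u_j$ with $\psi v_j+(1-\psi)u_j$. Since $v_j-u_j\to0$ in $L^p(Y)$, we obtain in the limit
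\[
\mu(B_t)\le\int_{B_t}\oH(\nabla v)+C\int_Y\oH(\nabla v)+C\mu(\overline Y),
\]
with $C=C(p,\Lambda)$. Letting $t'\downarrow t$, we arrive at
\[
\int_{B_t}\oH(\nabla w)\le\mu(B_t)\le\int_{B_t}\oH(\nabla v).
\]
Thus $w$ is a minimizer. The choice $v=w$ shows that $\mu=\oH(\nabla w)\,dy$, and \eqref{energy} follows.
\end{proof}

\subsection{Estimates on one large ball}
The next two lemmas are deterministic. Both remain true when $\delta$ is decreased.

\begin{Le}\label{step1}
For $\alpha\in(0,\alpha_0)$ there are $\lambda\in\{2^{-n}:n\ge1\}$ and $\delta\in(0,1)$ with the following property. If $h$ is admissible, $r\ge1/\delta$, $X_h(x,r)\le\delta$ and $u$ is a $\delta$-minimizer for $h$ on $B_r(x)$, then
\[
\fint_{B_{\lambda r}(x)}|\nabla u|^p\le\lambda^{p(\alpha-1)} .
\]
\end{Le}

\begin{proof}
Choose $\lambda$ with $\Lambda\lambda^{p(\alpha_0-\alpha)}<1$, and suppose that the claim fails for each $\delta=1/j$. After rescaling we are in the situation of Lemma \ref{compact}, with $\fint_{B_\lambda}|\nabla u_j|^p>\lambda^{p(\alpha-1)}$. By \eqref{energy} and Lemma \ref{decay},
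\[
\lambda^{p(\alpha-1)}\le\fint_{B_\lambda}\oH(\nabla w)\le\Lambda\lambda^{p(\alpha_0-1)},
\]
which contradicts the choice of $\lambda$.
\end{proof}

Because of the oscillations, $\nabla u_j$ is in general not close to $\nabla w$ in $L^p$. We shall compare it with a field built from cell minimizers of a fixed size, whose averages are controlled by \eqref{apriori}.

\begin{Le}\label{step2}
Let $H$ be uniformly convex and $p<q_1<q_0$. There is $C_1$ such that for every $K\ge1$ there is $\delta\in(0,1)$ with the following property. If $h$ is admissible and uniformly convex, $r\ge1/\delta$, $X_h(x,r)\le\delta$ and $u$ is a $\delta$-minimizer for $h$ on $B_r(x)$, then
\[
\Big|\Big\{y\in B_{r/8}(x):\ \fint_{B_\rho(y)}|\nabla u|^p>K^p\text{ for some }\rho\in[1/\delta,r/8]\Big\}\Big|\le C_1K^{-q_1}r^d .
\]
\end{Le}

\begin{proof}
Consider a convergent sequence as in Lemma \ref{compact}, with $H_j$ uniformly convex. Let $E_j$ be the set of all $y\in B_{1/8}$ such that $\fint_{B_\rho(y)}|\nabla u_j|^p>K^p$ for some $\rho\in[j/r_j,1/8]$. We shall prove that
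\begin{equation}\label{claim}
\limsup_{j\to\infty}|E_j|\le C_0K^{-q_1},\qquad C_0=C_0(d,N,p,\Lambda,q_1).
\end{equation}
The lemma then follows by contradiction, with $C_1=2C_0$.

\emph{Step 1: the comparison field.} Fix $\eps\in(0,1)$ and a finite union $V$ of closed dyadic cubes with $B_{1/4}\subset V\subset B_{1/2}$. By Lemma \ref{interp}, we can divide $V$ into finitely many rational cubes $U$ and choose rational matrices $\xi_U$ such that $\Xi=\sum_U\xi_U\chi_U$ satisfies
\[
\|\Xi-\nabla w\|_{L^{q_1}(V)}\le\eps,\qquad\|\Xi\|_{L^{q_1}(\R^d)}\le C .
\]
Choose an integer $L$ with $\oH_L(\xi_U)\le\oH(\xi_U)+\eps$ for all these $U$, and put $l_j=L/r_j$. The second term in \eqref{defX} and homogeneity give
\[
I_{j,U}:=\int_Um_{h_j}(\xi_U,y+Q_{l_j})\,dy\longrightarrow|U|\,\oH_L(\xi_U).
\]
The number $I_{j,U}$ is the mean over $s\in Q_{l_j}$ of the sums
\[
\sum_{y\in(s+l_j\Z^d)\cap U}l_j^d\,m_{h_j}(\xi_U,y+Q_{l_j}).
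\]
We fix $s$ for which the sum is at most $I_{j,U}$. The cubes $y+Q_{l_j}$ that occur in this sum and lie in $U$ will be called cells. They cover $U$ up to a set of measure $O(l_j)$.

On each cell, let $\varphi_j$ be the minimizer in the definition of $m_{h_j}(\xi_U,\cdot)$, and let $\varphi_j=0$ on the rest of $U$. Put $v_j(y)=\xi_Uy+\varphi_j(y)$ on $U$. By \eqref{apriori} and Poincar\'e's inequality on the cells, $\varphi_j\rightharpoonup0$ in $W^{1,p}(U)$. Moreover,
\begin{equation}\label{upper}
\limsup_{j\to\infty}\int_Uh_j(y,\nabla v_j)\le|U|\big(\oH(\xi_U)+\eps\big).
\end{equation}
We write $\nabla v_j$ for the field on $V$ defined in this way, cube by cube.

\emph{Step 2: closeness in $L^p$.} We use \eqref{energy}, \eqref{upper}, and Lemma \ref{gamma}(a) for $(u_j+v_j)/2$ on each $U$. Together with \eqref{smooth} for $\oH$, they give
\begin{multline*}
\limsup_{j\to\infty}\int_V\Big[h_j(y,\nabla u_j)+h_j(y,\nabla v_j)-2h_j\Big(y,\frac{\nabla u_j+\nabla v_j}2\Big)\Big]\\
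\le\int_V\Big[\oH(\nabla w)+\oH(\Xi)-2\oH\Big(\frac{\nabla w+\Xi}2\Big)\Big]+\eps|V|\le C\eps .
\end{multline*}
By \eqref{convex} and \eqref{hold}, it follows that $\limsup_j\|\nabla u_j-\nabla v_j\|^\tau_{L^p(V)}\le C\eps$.

\emph{Step 3: the level set.} Let $j\ge\sqrt d\,L$, $y\in B_{1/8}$ and $j/r_j\le\rho\le1/8$. Then $B_\rho(y)\subset V$, and every cell meeting $B_\rho(y)$ lies in $B_{2\rho}(y)$. Outside the cells we have $\nabla v_j=\Xi$, so \eqref{apriori} yields $\int_{B_\rho(y)}|\nabla v_j|^p\le\Lambda\int_{B_{2\rho}(y)}|\Xi|^p$. Consequently,
\[
\fint_{B_\rho(y)}|\nabla u_j|^p\le CM(|\Xi|^p)(y)+CM\big(\chi_V|\nabla u_j-\nabla v_j|^p\big)(y).
\]
Since $M$ is bounded on $L^{q_1/p}$ and of weak type $(1,1)$,
\[
\limsup_{j\to\infty}|E_j|\le C_0K^{-q_1}+CK^{-p}\eps^{p/\tau}.
\]
The sets $E_j$ do not depend on $\eps$, and \eqref{claim} follows as $\eps\to0$.
\end{proof}

\section{The proofs of the main results}\label{proofs}

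\subsection{The proof of Theorem \ref{T1}}
Take $\lambda$ and $\delta$ from Lemma \ref{step1}, and set $r_*=r_\delta$ and $\kappa=\delta/(\Lambda+3)$. Put
\[
\Psi(\rho)=\rho^{p(1-\alpha)}\fint_{B_\rho(x)}|\nabla u|^p,\qquad\Gamma=\sup_{r\le\rho\le R}\rho^{p(1-\alpha)}\fint_{B_\rho(x)}g^p .
\]
Let $\rho\in[r,R]$ be a power of two. By \eqref{defr}, $\rho\ge1/\delta$ and $X_H(x,\rho)\le\delta$. We apply Lemmas \ref{normal} and \ref{step1} on $B_\rho(x)$ with
\[
t^p=\max\Big\{\fint_{B_\rho(x)}|\nabla u|^p,\ \kappa^{-1}\fint_{B_\rho(x)}g^p\Big\}.
\]
This gives $\Psi(\lambda\rho)\le\max\{\Psi(\rho),\Gamma/\kappa\}$, an inequality that is trivial if $t=0$.

Let $R_0$ be the largest power of two not exceeding $R$. Then $\Psi\le2^d\Psi(R)$ on $[R_0,R]$, which settles the case $r\ge R_0$. If $\lambda^{k+1}R_0<r\le\lambda^kR_0$ with $k\ge0$, iteration gives
\[
\Psi(r)\le\lambda^{-d}\Psi(\lambda^kR_0)\le\lambda^{-d}\max\{2^d\Psi(R),\Gamma/\kappa\}.
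\]
This is \eqref{holder}.

An entire minimizer of $\int H(x,\nabla u)$ satisfies the Caccioppoli inequality $\fint_{B_R}|\nabla u|^p\le CR^{-p}\fint_{B_{2R}}|u|^p$, see \cite[Chapter 6]{Gi}. We insert it into \eqref{holder} with $x=0$ and $g=0$, and let $R\to\infty$. Under the growth assumption we find $\nabla u=0$ on every ball $B_r$ with $r\ge r_*(0)$. \qed

\subsection{The proof of Theorem \ref{T2}}
We use the level set method of Caffarelli and Peral \cite{CP}, which was brought to stochastic homogenization in \cite{AD}. Fix $q_1\in(q,q_0)$. Let $K\ge1$ be a number to be chosen, take $\delta$ from Lemma \ref{step2}, and set $r_*=r_\delta$ and $\kappa=\delta/(\Lambda+3)$. Call a ball $B_r(x)$ \emph{regular} if $r$ is a power of two and $r\ge r_*(x)$. We choose coordinates so that $B=B_R$, and put
\[
f=\chi_{B_{2R}}|\nabla u|^p,\qquad\Phi(y)=\sup\Big\{\Big(\fint_{B'}f\Big)^{1/p}:\ B'\ni y\text{ regular}\Big\},
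\]
with $\sup\emptyset=0$. The function $\Phi$ is lower semicontinuous, and it is bounded because $r_*\ge1$. The left-hand side of \eqref{cz} is at most $\fint_{B_R}\Phi^q$.

Let $R\le s<s'\le2R$ and $t>t_0$, where
\[
t_0^p=\Big(\frac{130R}{s'-s}\Big)^d\fint_{B_{2R}}f .
\]
Each point of $\{\Phi>t\}\cap B_s$ lies in a regular ball on which the mean of $f$ exceeds $t^p$. We replace this ball by the largest concentric regular ball with the same property. By the choice of $t_0$, its radius is less than $(s'-s)/65$. Vitali's lemma selects disjoint balls $B^i=B_{r_i}(x_i)$ of this kind such that the balls $5B^i$ cover $\{\Phi>t\}\cap B_s$. They satisfy
\begin{equation}\label{stop}
B^i\subset\{\Phi>t\},\qquad64B^i\subset B_{s'},\qquad\fint_{2^kB^i}f\le t^p\quad\text{for all }k\ge1 .
\end{equation}

Put $A=8^dK$. Let $y\in5B^i$ and $\Phi(y)>At$. Then $y$ lies in a regular ball $B'$, of radius $\rho$, on which the mean of $f$ exceeds $A^pt^p$. If $\rho\ge r_i$, then $B'\subset B_{8\rho}(x_i)$, and \eqref{stop} bounds this mean by $8^dt^p$, which is impossible. Therefore $1/\delta\le2\rho\le r_i$, and since $B'\subset B_{2\rho}(y)$,
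\[
\fint_{B_{2\rho}(y)}|\nabla u|^p>K^pt^p .
\]
If $\fint_{64B^i}g^p\le\kappa t^p$, then Lemmas \ref{normal} and \ref{step2} apply to $u/t$ on the regular ball $64B^i$. They give
\[
|\{\Phi>At\}\cap5B^i|\le C_2K^{-q_1}|B^i|,
\]
with $C_2$ independent of $K$. Otherwise, $M(\chi_{B_{2R}}g^p)>2^{-d}\kappa t^p$ on all of $5B^i$. Summing over $i$, we obtain
\[
|\{\Phi>At\}\cap B_s|\le C_2K^{-q_1}|\{\Phi>t\}\cap B_{s'}|+\big|\{M(\chi_{B_{2R}}g^p)>2^{-d}\kappa t^p\}\big| .
\]

Since $q<q_1$, we can fix $K$ so that $C_2A^qK^{-q_1}\le1/2$. We multiply by $qA^qt^{q-1}$, integrate over $t>t_0$ and use the boundedness of $M$ on $L^{q/p}$. This yields
\[
\int_{B_s}\Phi^q\le\frac12\int_{B_{s'}}\Phi^q+CR^d\Big(\frac R{s'-s}\Big)^{\frac{dq}p}\Big(\fint_{B_{2R}}f\Big)^{\frac qp}+C\int_{B_{2R}}g^q .
\]
The iteration lemma \cite[Lemma 6.1]{Gi} removes the first term on the right, and \eqref{cz} follows. \qed

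\subsection{The proof of Theorem \ref{T3}}
We use the following concentration inequality \cite[Proposition 2.1.1]{Ta}. If two events in a product of $n$ probability spaces have Hamming distance at least $t$, then the product of their probabilities is at most $\exp(-t^2/n)$.

Fix $\delta$. Let $X'(r)$ be a finite partial sum of the series $X_H(0,r)$, with so many terms that $X_H(0,r)\le X'(r)+\delta/2$ always holds. For $r\ge1$, the variable $X'(r)$ depends on at most $Cr^d$ of the $Z_k$.

Suppose that we change at most $\sigma r^d$ of these variables. Then $H$ changes only on a union of at most $\sigma r^d$ balls of radius $\ell$. The terms of the second kind in $X'(r)$ change by at most $C\sigma$, because the points $y$ for which $y+Q_{L_k}$ meets these balls form a set of measure at most $C\sigma r^d$. The terms of the first kind are controlled by Lemma \ref{stable}. Hence there is $\sigma>0$, independent of $r$, such that $X'(r)$ changes by at most $\delta/4$.

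The events $\{X'(r)\le\delta/4\}$ and $\{X'(r)>\delta/2\}$ thus have Hamming distance at least $\sigma r^d$. Since $X'(r)\to0$ almost surely, the first one has probability at least $1/2$ for all large $r$. For such $r$,
\[
\PP[X_H(0,r)>\delta]\le\PP[X'(r)>\delta/2]\le2\exp(-cr^d).
\]
If $R\ge2/\delta$ and $r_\delta(0)>R$, then $X_H(0,2^k)>\delta$ for some $2^k>R/2$. A union bound proves the theorem for large $R$. The remaining values of $R$ are covered by increasing $C$. \qed

\subsection{The proof of Corollary \ref{C1}}
We rescale to the ball $B_R$ with $R=1/\eps$ and normalize $\fint_{B_R}|\nabla u|^p=1$. By convexity, $u$ is a minimizer. In view of Morrey's growth lemma, it suffices to find a random variable $\mathcal Y$ with finite moments of all orders such that
\begin{equation}\label{morrey}
\fint_{B_r(x)}|\nabla u|^p\le C\mathcal Y\,(R/r)^{p(1-\alpha)}\qquad\text{for }x\in B_{R/2},\ 0<r\le R/2 .
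\end{equation}

Theorem \ref{T1} applies to the deterministic integrand $|\xi|^p$. By scaling, it holds for this integrand without any lower bound on the radii. We use it with $F(y,\xi)=a(y)|\xi|^p/a(x)$ on $B_{r_0}(x)$, where $r_0\le1/2$ is so small, in terms of the modulus of continuity of $a$, that \eqref{close} holds there with $g=0$. This reduces \eqref{morrey} to the case $r\ge r_0$.

Fix $\alpha'\in(\alpha,\alpha_0)$, let $r_*$ be the minimal radius for $\alpha'$, and put $\gamma=p(\alpha'-\alpha)$. Choose $k\in\Z^d$ with $|x-k|\le\sqrt d$, and set $\rho=r+\sqrt d+r_*(k)$. Then
\[
\fint_{B_r(x)}|\nabla u|^p\le C(\rho/r)^d(R/r)^{p(1-\alpha')}=C(\rho/r)^d(r/R)^\gamma(R/r)^{p(1-\alpha)} .
\]
Indeed, this is trivial if $\rho>R/4$. Otherwise it follows from \eqref{holder} for the balls $B_\rho(k)\subset B_{R/4}(k)\subset B_R$.

The factor $(\rho/r)^d(r/R)^\gamma$ is at most $C$ if $r\ge r_*(k)$, and at most $Cr_*(k)^{d+\gamma}R^{-\gamma}$ if $r_0\le r<r_*(k)$. Since $1+|k|\le CR$, we obtain \eqref{morrey} with
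\[
\mathcal Y=\sup_{k\in\Z^d}r_*(k)^{d+\gamma}(1+|k|)^{-\gamma}\ge1 .
\]
By Theorem \ref{T3}, $\EE\mathcal Y^n\le\EE\, r_*(0)^{n(d+\gamma)}\sum_k(1+|k|)^{-n\gamma}$ is finite whenever $n\gamma>d$. \qed

\subsection{The proof of Corollary \ref{C2}}
Since $p\le2$, we can fix $q\in(2p,q_0)$. Put $\ell_1=\ell+\sqrt d$. Decreasing $\delta$ in the proof of Theorem \ref{T2}, we may assume that $r_*\ge\ell_1$. As $|\mathcal E_\eps|\le C$, we may also assume that $R=1/\eps\ge\ell_1$.

The number $J=R^d\mathcal E_\eps$ is the minimum of $\int(H(x,\nabla u)-G(x/R)\cdot\nabla u)$. Let $u$ be a minimizer. Comparison with $0$ gives $\int_{\R^d}|\nabla u|^p\le|B_R|$, and \eqref{close} holds with $g=C\chi_{B_R}$. Let $J^k$ be the minimum obtained when $Z_k$ is replaced by an independent copy. Using $u$ as a competitor, we see that $J^k-J\le\Lambda\int_{B_\ell(k)}|\nabla u|^p$. The Efron--Stein inequality \cite[Theorem 3.1]{BLM} therefore gives
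\[
\Var J\le\sum_{k\in\Z^d}\EE(J^k-J)_+^2\le C\,\EE\int_{\R^d}\mathcal N^2,\qquad\mathcal N(x)=\int_{B_{\ell_1}(x)}|\nabla u|^p .
\]

If $B$ is a ball of radius at least $\ell_1$ and $x\in B$, then $\mathcal N(x)\le Cr_*(x)^d\fint_{B_{r_*(x)}(x)}\chi_{2B}|\nabla u|^p$. By H\"older's inequality, \eqref{cz} and the moment bounds from Theorem \ref{T3},
\[
\EE\int_B\mathcal N^2\le C|B|\Big[\Big(\frac{R^d}{|B|}\Big)^{q/p}+\fint_{2B}\chi_{B_R}\Big]^{2p/q}.
\]
For $B=B_{4R}$, the right-hand side is at most $CR^d$. For $j\ge2$, we cover the annulus $B_{2^{j+1}R}\setminus B_{2^jR}$ by $C(d)$ balls of radius $2^{j-2}R$ with centers in it. Their doubles do not meet $B_R$, so the annulus contributes at most $C2^{-jd}R^d$. Altogether $\Var J\le CR^d$, that is, $\Var\mathcal E_\eps\le C\eps^d$. \qed

\section{Appendix}

\begin{Le}\label{stable}
For every $\eps>0$ there is $\sigma>0$, depending only on $\eps,d,N,p,\Lambda$, with the following property. Let $U$ be a cube, and let $h,h'$ be admissible integrands that coincide on $U$ outside a set of measure at most $\sigma|U|$. Then $|m_h(\xi,U)-m_{h'}(\xi,U)|\le\eps$ for all $|\xi|\le1$.
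\end{Le}

\begin{proof}
By scaling we may take $U=Q_1$. Choose $\varphi\in W_0^{1,p}(U;\R^N)$ that satisfies \eqref{apriori} and is optimal for $m_h(\xi,U)$ up to $\eps/3$. Extend it by zero, and put $E_k=\{M(|\varphi|+|\nabla\varphi|)>2^k\}$. By Lipschitz truncation \cite{DMS}, there are Lipschitz maps $\varphi_k$, vanishing on $\partial U$, such that $|\nabla\varphi_k|\le C2^k$ and $\varphi_k=\varphi$ almost everywhere on $U\setminus E_k$.

Since $M$ is bounded on $L^p$, we have $\sum_{k\ge1}2^{kp}|E_k|\le C$. Thus for each $n$ there is $k\in\{1,\dots,n\}$ with $2^{kp}|E_k|\le C/n$. Using $\varphi_k$ as a competitor for $h'$, we find
\[
m_{h'}(\xi,U)\le m_h(\xi,U)+\frac\eps3+\frac Cn+C2^{np}\sigma .
\]
We choose first $n$ and then $\sigma$. The roles of $h$ and $h'$ can be exchanged.
\end{proof}

\begin{Le}\label{counter}
Let $d=5$, $N=14$ and $p=2$. The conclusions of Theorem \ref{T1} fail for some uniformly convex $H$ satisfying {\rm(S)} and {\rm(P)}. They also fail for some uniformly convex $H$ that is stationary and satisfies {\rm(I)}, but is not ergodic.
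\end{Le}

\begin{proof}
In these dimensions, \v Sver\'ak and Yan \cite{SY} constructed a smooth $f$ with $cI\le D^2f\le CI$ and a nonzero map $u\in W^{1,2}_{loc}(\R^d;\R^N)$, homogeneous of negative degree, such that $\diver Df(\nabla u)=0$. We may assume that $f(0)=0$ and $Df(0)=0$.

By scaling, $tu$ is a solution for every $t>0$. Hence $u$ solves the Euler--Lagrange system of
\[
f_T(\xi)=\frac1T\int_0^Te^{-2s}f(e^s\xi)\,ds .
\]
Along a sequence $T\to\infty$, these functions converge in $C^1_{loc}$ to a limit $h$ with $cI\le D^2h\le CI$. The limit is $2$-homogeneous, because $|t^{-2}f_T(t\xi)-f_T(\xi)|\le C|\log t|\,|\xi|^2/T$. After multiplication by a constant, $h$ is admissible and uniformly convex for some $\Lambda$.

By dominated convergence, $\diver Dh(\nabla u)=0$, so $u$ minimizes $\int h(\nabla u)$ on every ball. It is not constant, although $\fint_{B_R}|u|^2\to0$ as $R\to\infty$. Thus the Liouville property, and with it \eqref{holder}, fails for $H=h$. The same happens for $H(\xi)=h(\xi O)$, where $O$ is a single random matrix, uniformly distributed in $O(d)$. In this case the minimizer is $x\mapsto u(O^Tx)$.
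\end{proof}

\end{document}
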